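\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\nsp}{NSP}
\DeclareMathOperator{\maj}{maj}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathfrak B}
\newcommand{\At}{\mathfrak O}
\newcommand{\Q}{\mathbb Q}

\title{The Complexity of Network Satisfaction Problems for Relation Algebras with a Normal Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hirsch asked for the complexity of the network satisfaction problem of every finite relation algebra. We answer this question for all algebras with a normal representation: the problem is in P or NP-complete, and the classification is effective. This proves the Bodirsky--Pinsker tractability conjecture for normal representations. We also show that the criterion of Bodirsky and Kn\"auer for symmetric algebras with a flexible atom remains valid without symmetry, as they conjectured, and that it holds for all symmetric algebras with a normal representation. The proof constructs canonical polymorphisms without a Ramsey expansion. It relies on Bulatov's theorem on conservative constraints, the pseudo-Siggers theorem of Barto and Pinsker, and the classification of temporal constraints by Bodirsky and K\'ara.
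\end{abstract}

\section{Introduction}

A finite relation algebra $\A$ describes a system of binary relations together with the rules for composing them. Its \emph{network satisfaction problem} $\nsp(\A)$ asks whether a finite set of constraints from $\A$ can be satisfied in some representation of $\A$. Many problems of qualitative temporal and spatial reasoning have this form.

Hirsch~\cite{Hir96} proposed to classify the complexity of these problems. Some restriction on $\A$ is needed: $\nsp(\A)$ may be undecidable~\cite{Hir99}, and so is the question whether it is in P~\cite{BK23}. A natural restriction, also due to Hirsch, is that $\A$ has a \emph{normal representation}, one that is fully universal, square, and homogeneous. Then $\nsp(\A)$ is the constraint satisfaction problem (CSP) of a finitely bounded homogeneous structure~\cite{Bod18}, and the Bodirsky--Pinsker conjecture~\cite{BPP} predicts a dichotomy. This case of the conjecture is stated explicitly in~\cite[Section~1.1]{BJKKW}.

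The closest earlier result is by Bodirsky and Kn\"auer~\cite{BK22}, who proved the dichotomy for symmetric algebras with a flexible atom. They conjectured that either of the two hypotheses can be dropped from their theorem. Hardness criteria for normal representations appear in~\cite{BK20}. The algebras with at most three atoms were classified by Cristani and Hirsch~\cite{CH}, and those with four atoms by Bodirsky, Jahn, Kn\"auer, Kone\v{c}n\'y, and Winkler~\cite{BJKKW}.

We prove the dichotomy for all normal representations. The dividing condition, which we call \emph{tameness} (Definition~\ref{def:tame}), can be decided from the multiplication table.

\begin{theorem}\label{thm:main}
Let $\A$ be a finite relation algebra with a countable normal representation $\B$. Then
\begin{itemize}
\item $\A$ is tame, and $\nsp(\A)$ is in P, or
\item $\A$ is not tame, every finite structure has a primitive positive interpretation with parameters in $\B$, and $\nsp(\A)$ is NP-complete.
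\end{itemize}
\end{theorem}

For two large classes of algebras, tameness is the condition from~\cite{BK22}.

\begin{theorem}\label{thm:siggers}
Let $\A$ be a finite representable relation algebra with set of atoms $A_0$. Suppose that $\A$ has a flexible atom, or that $\A$ is symmetric and has a normal representation. If some conservative operation $f\colon A_0^6\to A_0$ preserves the allowed triples and satisfies the \emph{Siggers identity}
$$f(x,x,y,y,z,z)=f(y,z,x,z,x,y),$$
then $\nsp(\A)$ is in P. Otherwise, $\nsp(\A)$ is NP-complete.
\end{theorem}

This proves the first conjecture from~\cite{BK22}, and the second one for algebras with a normal representation. Section~\ref{sec:conclusion} explains why that proviso cannot be omitted.

\subsection{Proof Strategy}

By a theorem of Barto and Pinsker we may assume that $\B$ has a pseudo-Siggers polymorphism. Call an atom $a$ an \emph{order atom} if the transitive triangle with three edges $a$ is allowed and the cyclic one is forbidden.

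If there are no order atoms, we find for any two atoms a polymorphism that acts on them canonically and not as a projection. We then make it canonical on all atoms by composing polymorphisms repeatedly. This replaces the Ramsey expansions used in~\cite{BK22}. Bulatov's theorem now applies to the atom structure.

If there is an order atom, we show that it generates a linear order on the classes of an equivalence relation, and that this order interacts very little with the rest of the structure. Network satisfaction then reduces to cycle detection and to two problems with fewer order atoms.

\subsection{Organisation of the Article}

Section~\ref{sec:prelim} fixes notation and states the results that we use. Canonisation is treated in Section~\ref{sec:canon}. Sections~\ref{sec:noorder} and~\ref{sec:order} deal with algebras without and with order atoms. The algorithm is given in Section~\ref{sec:alg}, and the two theorems are derived in Section~\ref{sec:proof}.

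\section{Preliminaries}\label{sec:prelim}

See~\cite{BK22} and~\cite{Book} for background on relation algebras and CSPs.

\subsection{Normal Representations}

Let $\A$ be a finite relation algebra with atoms $A_0$. A triple of atoms $(c,d,e)$ is \emph{allowed} if $e\leq c\circ d$. An atom $e\not\leq\id$ is \emph{flexible} if $e\leq c\circ d$ for all atoms $c,d\not\leq\id$. A \emph{configuration} (a closed atomic network) on a set $V$ is a map $s\colon V^2\to A_0$ with
$$s(x,x)\leq\id,\qquad s(y,x)=s(x,y)^\smile,\qquad s(x,z)\leq s(x,y)\circ s(y,z).$$

Throughout, $\B$ is a normal representation of $\A$ with a countable, possibly finite, domain $B$, and $G=\Aut(\B)$. We identify the elements of $\A$ with relations on $B$. Normality means that the atoms partition $B^2$, and that every finite configuration is induced by a map $V\to B$ which is unique up to $G$. Consequently, countable configurations are induced by maps as well, and a realisation of a finite part of a configuration extends to the whole. We often use the same letter for a configuration and a realisation.

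The atoms are the orbits of $G$ on $B^2$. We write $[p]$ or $[x,y]$ for the atom containing $p=(x,y)$. The orbits on $B$ are called \emph{sorts}. An instance of $\nsp(\A)$ is a map $\ell\colon V^2\to A$ with $V$ finite. It is satisfiable if and only if it has a \emph{solution}, that is, a configuration $s$ with $s(p)\subseteq\ell(p)$ for all $p$. In particular, $\nsp(\A)$ is in NP.

\begin{definition}
An atom $a$ is an \emph{order atom} if $a\subseteq a\circ a$ and $a^\smile\not\subseteq a\circ a$.
\end{definition}

\subsection{Polymorphisms and the Atom Structure}

One auxiliary problem will have two kinds of variables, so we work in a slightly more general setting. Let $\Pi$ be a partition of $B$ into $G$-invariant \emph{parts}. A \emph{box} is a product of two parts. An $n$-ary \emph{$\Pi$-polymorphism} is a map $f\colon\bigcup_{S\in\Pi}S^n\to B$ such that
$$[f(\bar x),f(\bar y)]\in\{[x_1,y_1],\dots,[x_n,y_n]\}$$
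for all $\bar x,\bar y$ in its domain. These maps include $G$ and are closed under composition. For $\Pi=\{B\}$ they are the polymorphisms of $\B$.

A \emph{position} is a tuple $(p_1,\dots,p_n)$ of pairs from one box. Its \emph{type} is $([p_1],\dots,[p_n])$. The \emph{value} of $f$ at this position is the atom $[f(p_1,\dots,p_n)]$, where $f$ is applied componentwise. A \emph{partial behaviour} prescribes a value for some of the types, and $f$ has this behaviour if it takes the prescribed value at all positions of these types. We call $f$ \emph{canonical} if it has a behaviour $\bar f$ defined on all types. Two facts will be used repeatedly.

\begin{description}
\item[Shifting.] A \emph{shift} of $f$ is an operation $f(\alpha_1x_1,\dots,\alpha_nx_n)$ with $\alpha_i\in G$. It has the same partial behaviours as $f$. A value that $f$ takes at one position is taken by some shift at any given position of the same type.
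\item[Compactness.] Suppose that values are prescribed at some positions, and any finitely many of the prescriptions are met by a $\Pi$-polymorphism. Then all of them are met by one. Indeed, the configurations on $\bigcup_S S^n$ that are induced by $\Pi$-polymorphisms form a closed subset of a power of $A_0$.
\end{description}

The structure $\At_\Pi$ has domain $A_0$. Its relations are all subsets of $A_0$, the graph of converse on each box, and the allowed triples in each product of three boxes. For $\Pi=\{B\}$ this is the \emph{atom structure} $\At$ from~\cite{BK22}. The polymorphisms of $\At$ are precisely the conservative operations that preserve the allowed triples, because $d=c^\smile$ holds if and only if $c\circ d$ meets $\id$. Applied pointwise, they map configurations to configurations.

\subsection{The Universal-Algebraic Approach}

\begin{theorem}[\cite{Post}]\label{thm:post}
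An idempotent clone on $\{0,1\}$ that does not consist of projections contains $\min$, $\max$, the majority, or the minority operation.
\end{theorem}

\begin{theorem}[\cite{Bulatov,Siggers}]\label{thm:bulatov}
Consider a finite structure whose relations include all subsets of the domain. Either all its polymorphisms are projections on some two-element set, or it has a Siggers polymorphism. In the latter case its CSP is in P.
\end{theorem}

Finding a solution of a network, with a prescribed part for each variable, is an instance of the CSP of $\At_\Pi$ with variable set $V^2$. So this problem is in P if $\At_\Pi$ has a Siggers polymorphism.

A polymorphism $\sigma$ is \emph{pseudo-Siggers} if $e_1\sigma(x,x,y,y,z,z)=e_2\sigma(y,z,x,z,x,y)$ holds identically for some endomorphisms $e_1,e_2$.

\begin{theorem}[\cite{BP}]\label{thm:bp}
A finite or countable $\omega$-categorical model-complete core has no pseudo-Siggers polymorphism if and only if it interprets all finite structures primitively positively with parameters. If this is the case and the signature is finite, its CSP is NP-hard.
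\end{theorem}

Endomorphisms of $\B$ preserve all atoms, so the theorem applies to $\B$. We say that $(\B,\Pi)$ satisfies (S) if there is a $\Pi$-polymorphism $\sigma$ with
\begin{equation}\tag{S}
[\sigma(p,p,q,q,r,r)]=[\sigma(q,r,p,r,p,q)]\quad\text{for all $p,q,r$ from a common box.}
\end{equation}
A pseudo-Siggers polymorphism of $\B$ gives (S) for $\Pi=\{B\}$.

Finally, we recall three binary operations on $\Q$ from~\cite{BKara}. The operation $\mathrm{ll}$ is injective. It puts the pairs $(x,y)$ with $x\leq0$ first, ordered lexicographically by $(x,y)$, and orders the others lexicographically by $(y,x)$. The operations $\mathrm{mi}$ and $\mathrm{mx}$ order pairs by $\min(x,y)$ first. Among pairs with the same minimum, $\mathrm{mi}$ takes three values, according to whether $x=y$, $x>y$, or $x<y$, and $\mathrm{mx}$ takes two, according to whether $x=y$ or not. The \emph{dual} of $g$ is $-g(-x,-y)$.

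\begin{theorem}[\cite{BKara}; for this form see {\cite[Chapter~12]{Book}} and Theorem~\ref{thm:bp}]\label{thm:temporal}
A first-order expansion of $(\Q;<)$ with a pseudo-Siggers polymorphism is preserved by $\min$, $\mathrm{mx}$, $\mathrm{mi}$, $\mathrm{ll}$, or one of their duals.
\end{theorem}

\section{Canonisation by Composition}\label{sec:canon}

In this section and the next, $\Pi$ is arbitrary and ``polymorphism'' means $\Pi$-polymorphism.

\subsection{Binary Polymorphisms}

\begin{lemma}\label{lem:binary}
Let $\mathcal F\neq\emptyset$ be the set of all binary polymorphisms with a given partial behaviour. Then $\mathcal F$ contains a canonical $f$ such that $\bar f(c,d)=c$ whenever some member of $\mathcal F$ has value $c$ at some position of type $(c,d)$.
\end{lemma}
\begin{proof}
Call these types \emph{good}. For $f,g\in\mathcal F$ the operation $f(x,g(x,y))$ is in $\mathcal F$. At a position of any type $(c,d)$ it has value $c$ if $g$ does. Suppose that $g$ has value $d$ at a position $(p,q)$ of good type $(c,d)$. Then $(p,g(p,q))$ has type $(c,d)$ too, so by shifting we can choose $f$ such that the composition has value $c$ at $(p,q)$. Induction and compactness give a member of $\mathcal F$ that takes the first entry of the type at all positions of good type. At the other positions every member takes the second entry.
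\end{proof}

\subsection{Ternary Polymorphisms}

\begin{proposition}\label{prop:ternary}
Let $a,b$ be distinct atoms in one box. If a polymorphism $m$ behaves on $\{a,b\}$ like the majority or the minority operation, then some canonical polymorphism behaves in the same way on $\{a,b\}$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:binary}, with the arguments exchanged, gives a canonical binary $u$ that is the first projection on $\{a,b\}$ and has the following property. If $\bar u(c,d)=c$, then \emph{every} binary polymorphism that is the first projection on $\{a,b\}$ has value $c$ at all positions of type $(c,d)$. Call $c,d$ \emph{tied} if $\bar u(c,d)=c$ and $\bar u(d,c)=d$.

\medskip
\underline{Claim:} If $f$ behaves on $\{a,b\}$ like a projection, the majority, or the minority, then it behaves in the same way on every tied pair $\{c,d\}$.

A position whose type has exactly the entries $c,d$ consists of images of one $p\in c$ and one $q\in d$ under automorphisms. So the value of $f$ there is the value at $(p,q)$ of a binary operation obtained from a shift of $f$ by identifying variables. This operation is a projection on $\{a,b\}$, and hence the same projection on $\{c,d\}$. This proves the claim.

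\medskip
Consider triples $\Phi=(\phi_1,\phi_2,\phi_3)$ of canonical ternary polymorphisms where $\phi_i$ is the $i$-th projection on $\{a,b\}$. Such a triple maps types to types. Choose $\Phi$ so that the number of distinct entries of $\Phi(\tau)$, summed over all types $\tau$, is minimal. Let $\mathcal T$ be the set of all types $\Phi(\tau)$. The entries of each $\tau\in\mathcal T$ are pairwise tied: if $\bar u(\tau_i,\tau_j)=\tau_j\neq\tau_i$, then replacing every $\phi_k$ by $u(\phi_k,\phi_j)$ lowers the sum. It suffices to find $g$ that behaves like $m$ on $\{a,b\}$ and has a constant value on each type in $\mathcal T$, since $g\circ\Phi$ is then as required. From now on we only consider types in $\mathcal T$.

\medskip
\underline{Case 1:} majority. Let $\mathcal F$ consist of the polymorphisms that are the majority on $\{a,b\}$. For $g,g'\in\mathcal F$ we have $m(g,g',x_i)\in\mathcal F$. By the claim, at a position of type $\tau$ this operation has value $\tau_i$ if $g$ or $g'$ does, and it keeps every value on which $g$ and $g'$ agree.

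Let $\mathcal F_1$ consist of those members of $\mathcal F$ that are constantly $\tau_1$ on each type $\tau$ on which some member of $\mathcal F$ attains $\tau_1$. Shifting, composition with $i=1$, and compactness show that $\mathcal F_1\neq\emptyset$. The set $\mathcal F_1$ is closed under composition with $i=2$. So, in the same way, some $g\in\mathcal F_1$ is constantly $\tau_2$ on each type on which a member of $\mathcal F_1$ attains $\tau_2$. On the remaining types $g$ is constantly $\tau_3$.

\medskip
\underline{Case 2:} minority. We show that $g=m$ works. Otherwise $m$ takes two values on some type, whose three entries are distinct by the claim. By symmetry, let the type be $(c,d,e)$ and the values be $c$ and $d$. Let $\mathcal F$ consist of the ternary polymorphisms that are the second projection on $\{a,b\}$. Take a position of type $(c,d,e)$ and shifts $m',m''$ of $m$ with values $c$ and $d$ there. Then $m(m',m'',x_2)$ is in $\mathcal F$ and has value $c$ there.

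For $w,w'\in\mathcal F$ we have $w'(x_1,w,x_3)\in\mathcal F$. If $w$ has value $\tau_1$ or $\tau_3$ at a position of type $\tau$, the composition keeps this value by the claim. Otherwise $w'$ is evaluated at a position of type $\tau$, and by shifting $w'$ we can obtain any value that $w'$ attains on $\tau$. We can therefore run the two stages of Case~1, first for $\tau_1$ and then for $\tau_3$. The result is some $w\in\mathcal F$ that is constant on each type in $\mathcal T$ and has value $c$ on $(c,d,e)$. Now $(\phi_1,w\circ\Phi,\phi_3)$ contradicts the choice of $\Phi$.
\end{proof}

\section{Relation Algebras without Order Atoms}\label{sec:noorder}

The aim of this section is the following statement. Its hypotheses are assumed throughout the section.

\begin{theorem}\label{thm:noorder}
If $\A$ has no order atom and $(\B,\Pi)$ satisfies (S), then $\At_\Pi$ has a Siggers polymorphism.
\end{theorem}

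\subsection{Closed Walks}

\begin{lemma}\label{lem:cycle}
Let $p,q\in B^2$ lie in the same atom. Then the $G$-orbit of $(p,q)$, viewed as a digraph on this atom, has a closed directed walk through the edge $(p,q)$.
\end{lemma}
\begin{proof}
Otherwise the orbit has no closed walk at all, and its transitive closure is a $G$-invariant strict order $\prec$ with an infinite chain of pairs $p_n=(x_n,y_n)$. By Ramsey's theorem we may assume that all $(p_m,p_n)$ with $m<n$ lie in one orbit.

Take three formal pairs indexed by $\mathbb Z_3$, and label any two consecutive ones like $(p_0,p_1)$. Since $\prec$ has no cycles, this is not a configuration. So some triangle meeting all three pairs is forbidden. By symmetry, two of its vertices are first components. Put $e=[x_0,x_1]$ and write $\to$ for $e$. We have $e\subseteq e\circ e$ and $e$ is not an order atom, so the cyclic $e$-triangle is allowed. The third vertex is therefore a second component. With $c=[x_0,y_1]$ and $c'=[x_1,y_0]$, this means that
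\begin{equation}\label{eq:forb}
\text{there are no $x,x',y$ with $x\to x'$, $[x,y]=c'$, and $[x',y]=c$.}
\end{equation}
The triple $(x_2,x_0,y_1)$ now shows that $e\neq e^\smile$. Hence $e$ realises every countable tournament. Fix a copy $T\subseteq B$ of the random tournament.

All polymorphisms preserve the relation
$$R(u,v,x,x'):\Leftrightarrow\exists y\,\big(c(u,y)\wedge c'(v,y)\wedge(c\cup c')(x,y)\wedge(c\cup c')(x',y)\big).$$
It contains $(x_{2i},x_{2j},x_{2k},x_{2l})$ whenever $i<j$, as witnessed by $y_{2i+1}$. So it contains every tuple with $u\to v$ whose entries form a transitive tournament. By~\eqref{eq:forb}, it contains no tuple such that $v\to x$, $x'\to u$, and $x=x'$ or $x\to x'$.

Let $f$ be an $n$-ary polymorphism, $\tau\in\{e,e^\smile\}^n$, and $\bar x\in T^n$. Consider $\bar u,\bar v\in T^n$ with $[x_i,u_i]=[x_i,v_i]=\tau_i$ for all $i$. If $u_i\to v_i$ for all $i$, then $(u_i,v_i,x_i,x_i)\in R$, so $f(\bar x)\to f(\bar u)$ implies $f(\bar x)\to f(\bar v)$. Any such $\bar u,\bar v$ are joined by three steps of this kind. Thus $[f(\bar x),f(\bar u)]$ depends only on $\bar x$ and $\tau$. Taking converses, it also depends only on $\bar u$ and $\tau$. Any two choices of $\bar x$ have a common $\bar u$, so it depends only on $\tau$.

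Hence $\sigma$ induces an idempotent Siggers operation on $\{e,e^\smile\}$ that commutes with converse. It preserves $\{e,e^\smile\}^3\setminus\{(e,e,e)\}$, because these are exactly the triples from $\{e,e^\smile\}^3$ that occur as $([v,x],[x,x'],[x',u])$ in $R\cap T^4$. No operation from Theorem~\ref{thm:post} both commutes with converse and preserves this relation, a contradiction.
\end{proof}

\subsection{Polymorphisms on Two Atoms}

The next proof factors by an invariant equivalence relation that refines the partition into orbits. This idea is related to the smooth approximations of Mottet and Pinsker~\cite{MP}.

\begin{proposition}\label{prop:two}
For distinct atoms $a,b$ in one box, some polymorphism behaves on $\{a,b\}$ like $\min$, $\max$, the majority, or the minority.
\end{proposition}
\begin{proof}
Suppose not. The polymorphisms act on $X=a\cup b$. A relation on $X$ is \emph{invariant} if they preserve it. There are finitely many invariant relations of each arity, and they are closed under primitive positive definitions. Give the elements of $a$ colour $0$ and those of $b$ colour $1$. The \emph{pattern} of a relation is the set of colour vectors of its tuples. Both colour classes are invariant. So the patterns of invariant relations are closed under projection and under \emph{pinning}, by which we mean fixing the colour of a coordinate and deleting it.

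\medskip
\underline{Step 1: four relations.} Each of the four Boolean operations $\mu$ violates some pattern. Indeed, for a finite set of positions $S\subseteq X^n$ the relation $\{f|_S : f\text{ an $n$-ary polymorphism}\}$ is invariant and contains the projections. If $\mu$ preserves its pattern, then some $f$ behaves like $\mu$ on $S$. By compactness this fails for some $S$.

Take a pattern $M$ of least arity violated by $\mu$, say $t=\mu(t_1,\dots,t_n)\notin M$ with $t_i\in M$. By minimality there is no coordinate in which all $t_i$ agree, and $M$ contains all tuples that differ from $t$ in exactly one coordinate. For $\min$ we get $t=0\dots0$ and for $\max$ we get $t=1\dots1$, with arity at least two. For the majority the arity is at least three. Pinning gives
\begin{itemize}
\item invariant relations $N_0,N_1$ whose patterns contain $01$ and $10$ and omit $00$ and $11$, respectively;
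\item a ternary invariant relation $R$ whose pattern omits some tuple but contains its three neighbours.
\end{itemize}
For the minority, let $M_0,M_1$ arise from $M$ by pinning the last coordinate. Then $M_0$, $M_1$, and $M_0\cup M_1$ are nonempty affine spaces over $\mathbb F_2$. If neither of $M_0,M_1$ properly contained the other, they would be equal or complementary hyperplanes of their union, and $M$ would be affine. So let, say, $M_0\subsetneq M_1$. For any $r\in M_0$ and $r'\in M_1\setminus M_0$, the tuples $r0,r1,r'1$ witness the violation, so $r$ and $r'$ differ everywhere. Thus $M=\{r0,r1,r'1\}$, and projecting gives
\begin{itemize}
\item a binary invariant relation $I$ whose pattern has exactly three tuples.
\end{itemize}

\underline{Step 2: a rigid quotient.} Let $\theta$ be the largest invariant equivalence relation on $X$ with monochromatic classes. It exists because the join of two such relations is a finite composition. We pass to the algebra $Z=X/\theta$, with colour classes $Z_0,Z_1$, and to the images of the four relations. Let $\Gamma$ be the group of permutations of $Z$ with invariant graph. It is finite. Its members commute with all polymorphisms, and in particular with $G$.

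Let $J\subseteq Z^2$ be invariant with a pattern that contains $00,11$ and is not full. We claim that the set $J_=$ of its monochromatic pairs is the graph of a member of $\Gamma$. By Lemma~\ref{lem:cycle} and the transitivity of $G$ on each colour, some power of $J$ is reflexive. So some power $J^m$ with $m\geq2$ is a preorder. Colours are monotone along $J$, so $J^m\cap J^{-m}$ has monochromatic classes and is equality by the choice of $\theta$. By Lemma~\ref{lem:cycle}, every monochromatic pair of $J^m$ is in $J^{-m}$. Thus $(J_=)^m$ is equality. It follows that $J_=$ is a permutation and equals the invariant relation $J\cap J^{-(m-1)}$.

This applies to $J=N_1\circ N_0$. The relation $N'=N_0\circ J^{m-1}$ omits $00$, and $N_1\circ N'$ is reflexive. So $\nu=N_1\cap (N')^{-1}$ has pattern $\{01,10\}$. By the claim $\nu\circ\nu$ is a permutation, so $\nu\in\Gamma$. Using $\nu$ we can exchange the colours in any coordinate of an invariant relation. In particular, the claim also holds with $01,10$ in place of $00,11$, for the bichromatic pairs.

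\medskip
\underline{Step 3: coordinates.} We may now assume that the pattern of $R$ contains $000,110,101$ and omits $100$. Apply Step~2 to the three binary relations obtained by pinning one coordinate to its value in $100$. After applying members of $\Gamma$ to the last two coordinates, the tuples of $R$ with colours $000$, $110$, $101$ are exactly
\begin{equation}\label{eq:R}
(z,z,z),\qquad(w,w,\delta w),\qquad(w,\delta^{-1}w,w)\qquad(z\in Z_0,\ w\in Z_1),
\end{equation}
where $\delta\in\Gamma$ exchanges the colours. The formula $R(z,z,z')\wedge z'\in Z_0$ defines a homomorphism from $Z$ to $Y:=Z_0$ that is the identity on $Z_0$ and $\delta$ on $Z_1$. Together with the colour it identifies $Z$ with $Y\times\{0,1\}$. In these coordinates $\delta(y,1)=(y,0)$, and a polymorphism acts by
$$f\big((y_1,\epsilon_1),\dots,(y_n,\epsilon_n)\big)=\big(f(\bar y),f_{\bar y}(\bar\epsilon)\big)$$
for idempotent Boolean operations $f_{\bar y}$. Let $\mathscr D$ be the set of all these operations. Fix $y_0\in Y$. Composing with elements of $G$, we can write each member of $\mathscr D$ as $f_{(y_0,\dots,y_0)}$ with $f(y_0,\dots,y_0)=y_0$. So $\mathscr D$ is a clone, and by (S) it contains a Siggers operation.

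\medskip
\underline{Step 4: twists.} Suppose that $(y,\epsilon)\mapsto(\pi^\epsilon y,1-\epsilon)$ is in $\Gamma$ for a non-identity permutation $\pi$ of $Y$. We show that $\pi$ has order two and that $\mathscr D$ contains the minority.

Since $\pi$ commutes with $G$, its cycles have a common finite length $k\geq2$. Identify the cycle of $y_0$ with $\mathbb Z_k$, with $y_0=0$ and $\pi y=y+1$. Let $g=f_{\bar0}\in\mathscr D$ with $f(\bar 0)=0$. As $f$ commutes with the given permutation, it preserves $\mathbb Z_k$ and
\begin{equation}\label{eq:twist}
f(\bar y+\bar\epsilon)=f(\bar y)+f_{\bar y}(\bar\epsilon)\qquad(\bar y\in\mathbb Z_k^n,\ \bar\epsilon\in\{0,1\}^n).
\end{equation}
Assume that $k\geq3$. For $\bar\epsilon,\bar\epsilon'$ with disjoint supports, the equation
$f_{\bar y}(\bar\epsilon+\bar\epsilon')=f_{\bar y}(\bar\epsilon)+f_{\bar y+\bar\epsilon}(\bar\epsilon')$
holds modulo $k$ and therefore in $\mathbb Z$. Let $u_i$ be the $i$-th unit vector and $d_i(\bar y)=f_{\bar y}(u_i)\in\{0,1\}$. The sum of $d_i$ over $\bar y+\mathbb Z_ku_i$ is divisible by $k$, so $d_i$ is constant on this set. Summing
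$$d_i(\bar y)+d_j(\bar y+u_i)=d_j(\bar y)+d_i(\bar y+u_j)\qquad(j\neq i)$$
over the same set gives $d_i(\bar y)=d_i(\bar y+u_j)$. Hence the $d_i$ are constants and $g(\bar\epsilon)=\sum_i d_i\epsilon_i$ in $\mathbb Z$. So every $g\in\mathscr D$ is a projection, a contradiction.

Thus $k=2$, and~\eqref{eq:twist} becomes
\begin{equation}\label{eq:two}
f_{\bar y}(\bar\epsilon)=g(\bar y+\bar\epsilon)+g(\bar y)\pmod 2.
\end{equation}
Taking $\bar\epsilon=1\dots1$ shows that $g$ commutes with negation. By Theorem~\ref{thm:post}, $\mathscr D$ contains the minority or the majority. In the latter case~\eqref{eq:two} shows that it also contains the majority with one input negated, and therefore the minority
$$\maj\big(\maj(\neg x,y,z),\maj(x,\neg y,z),\maj(x,y,\neg z)\big).$$

\underline{Step 5: the contradiction.} We have $\delta^{-1}(y,\epsilon)=(\pi^\epsilon y,1-\epsilon)$ for some permutation $\pi$. If $\pi$ is the identity, then each pair in the graph of $\delta$ and each tuple in~\eqref{eq:R} lies over a single element of $Y$. This excludes $\min$, $\max$, and the majority from $\mathscr D$. So $\mathscr D$ contains the minority, either by Theorem~\ref{thm:post} or by Step~4.

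By Step~2 we may assume that $I$ has pattern $\{00,01,11\}$ and that $I_=$ is equality. Let $W=\{(y,y') : ((y,0),(y',1))\in I\}$. If $W$ meets the diagonal, then $I$ has pairs with colours $00,01,11$ over $y_0$, and the minority produces the colours $10$. So $W$ is irreflexive. The invariant relation
$$\big\{((y,\epsilon),(y',\epsilon')) : ((y,\epsilon),(y',1))\in I\text{ and }((y,0),(y',\epsilon'))\in I\big\}$$
then consists of the pairs $((y,1),(y,0))$ and the pairs $((y,0),(y',1))$ with $(y,y')\in W$. By Step~2 it is in $\Gamma$, and Step~4 applies to its inverse with $\pi=W^{-1}$. In the notation of Step~4, let $g$ be the minority and apply $f$ to the three pairs
$$((0,1),(0,1)),\qquad((0,0),(1,1)),\qquad((0,0),(0,0))$$
of $I$. By~\eqref{eq:two} the result has colours $g(1,0,0)=1$ and $f_{(0,1,0)}(1,1,0)=0$. But $I$ omits $10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noorder}]
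Order the boxes linearly. The behaviour of a canonical polymorphism extends to a polymorphism of $\At_\Pi$: on a tuple that meets several boxes, return the first entry from the highest of them. For two atoms in different boxes, the extension of a binary projection is symmetric on them. For two atoms in one box, Proposition~\ref{prop:two}, Lemma~\ref{lem:binary}, and Proposition~\ref{prop:ternary} give a behaviour that is not a projection on them. Now apply Theorem~\ref{thm:bulatov}.
\end{proof}

\section{Relation Algebras with an Order Atom}\label{sec:order}

In this section $\Pi=\{B\}$. We will see that under (S) every order atom belongs to an object of the following kind.

\begin{definition}\label{def:layer}
A \emph{layer} on a sort $P$ is a triple $(E,F,<)$ of elements of $\A$ such that
\begin{enumerate}
\item $F\subsetneq E$ are equivalence relations on $P$; the classes of $E$ are called \emph{lines} and those of $F$ are called \emph{cells};
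\item ${<}\subseteq E$ is the relation induced by a strict linear order on the cells of each line;
\item $c\subseteq g\circ d$ for all atoms $c,d,g\subseteq{<}$.
\end{enumerate}
\end{definition}

By the last condition, a triangle labelled with atoms from $E\setminus F$ is allowed unless it is cyclic. Every atom $a\subseteq{<}$ is an order atom and generates the equivalence relation $E$.

\subsection{Polymorphisms on Chains}

Let $a$ be an order atom. It is contained in $P^2$ for a sort $P$. Write $x\to y$ for $(x,y)\in a$, and call $x$ a \emph{predecessor} of $y$. There are no closed walks of length at most three. A \emph{chain} is a subset of $P$ that is linearly ordered by $\to$. Every countable linear order is realised by a chain.

\begin{lemma}\label{lem:chain}
Assume (S). After possibly replacing $a$ by $a^\smile$, the following holds for all finite chains $C,C'$.
\begin{enumerate}
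\item Let $z$ be the last element of $C$. There is a binary polymorphism $f$ such that for all $x\to y$ in $C$ and $y'\to x'$ in $C'$,
$$f(x,x')\to f(y,y')\ \text{ if }y=z,\qquad f(y,y')\to f(x,x')\ \text{ if }y\neq z.$$
\item For each $(x,x')\in C\times C'$ there is a binary polymorphism $f$ that takes the value $f(x,x')$ nowhere else on $C\times C'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $\Q$ with a chain. Let $\mathfrak T$ be the structure on $\Q$ with the restrictions of all primitively positively definable relations of $\B$. By homogeneity it is a first-order expansion of $(\Q;<,\neq)$. The set $\sigma(\Q^6)$ is a tournament without cyclic triangles, hence a chain. Composing $\sigma$ with an embedding of this chain into $\Q$ gives a polymorphism of $\mathfrak T$. By (S), the two sides of the Siggers identity induce the same weak order on $\Q^3$. So they can be made equal by two self-embeddings of $(\Q;<)$, and Theorem~\ref{thm:temporal} applies.

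The operations $\min$, $\mathrm{mx}$, and their duals violate $\neq$. Reversing $a$ if necessary, $\mathfrak T$ is therefore preserved by the dual $g$ of $\mathrm{ll}$ or of $\mathrm{mi}$. For finite $S\subseteq\Q^2$, the restrictions to $S$ of the binary polymorphisms of $\B$ form a primitively positively definable relation~\cite{BN} that contains both projections. Hence $g|_S$ extends to a polymorphism of $\B$.

It remains to move $C$ and $C'$ into $\Q$ by two automorphisms. For~(1), put $z$ above $1$, the rest of $C$ below $-1$, and $C'$ between $-1$ and $1$. For~(2), send both $x$ and $x'$ to $0$.
\end{proof}

Statement~(2) is not affected by reversing $a$, so it holds for every order atom.

\subsection{From Order Atoms to Layers}

\begin{proposition}\label{prop:layer}
Assume (S). For every order atom $a$ there is a layer $(E,F,<)$ with ${<}=a\circ a$.
\end{proposition}
\begin{proof}
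The reverse of a layer is a layer, so we may assume that Lemma~\ref{lem:chain} holds for $a$. Put ${<}=a\circ a\supseteq a$, and let $D=a^\smile\circ a$ be the set of pairs with a common predecessor. Checking triangles gives two facts.
\begin{itemize}
\item[(i)] A finite set $S$ with $S^2\subseteq D$ has a common predecessor.
\item[(ii)] If $x\to y\to z$, then there is an $m$ with $x\to m$ and $y\to m\to z$.
\end{itemize}
Below, $f$ is always taken from Lemma~\ref{lem:chain}(1).

\medskip
\underline{Claim 1:} ${<}\subseteq D$.

Let $x\to y\to z$, take $m$ from~(ii), and let $C=C'=\{x,y,m\}$. Then $f(y,y)\to f(m,x)$, and $f(m,x)$ equals or is a predecessor of $f(z,x)$. The atom $[f(y,y),f(z,x)]$ is $a$ or $a^\smile$, so it is $a$. In the same way, $f(y,y)\to f(x,m)$ gives $f(y,y)\to f(x,z)$. Thus $D$ contains the atom $[f(x,z),f(z,x)]$, which is $[x,z]$ or its converse.

\medskip
\underline{Claim 2:} If the vertices of a walk $v\to w\to\dots\to x$ of positive length have a common predecessor $u$, then $v<x$.

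Take $C=\{u,v,w\}$ and $C'=\{u,v\}$. Put $o=f(u,v)$ and $\phi(y)=f(y,u)$. Then
\begin{equation}\label{eq:phi}
\phi(v)\to o\to\phi(w),\qquad[o,\phi(y)]\in\{[u,y],a^\smile\},
\end{equation}
and $\phi$ preserves the atom of every pair that it does not collapse. For each vertex $y$ of the walk, $o\to\phi(y)$ or $\phi(y)\to o$. Since there are no short closed walks, the first alternative propagates from $w$ to $x$. So $\phi(v)<\phi(x)$, and hence $v<x$.

By Claim~1 and~(i), a closed walk of length four would have a common predecessor, contrary to Claim~2. So $<$ is asymmetric.

\medskip
\underline{Claim 3:} $<$ is transitive.

Let $x<y\to z$. Let $x_0$ be a common predecessor of $x,y$, take $m$ from~(ii) for $x_0\to y\to z$, and let $C=C'=\{x_0,y,m\}$. Then $f(y,y)\to f(m,x_0)\to f(z,x)$. The atom $[f(y,y),f(z,x)]$ is $a$ or $[y,x]$, so by asymmetry it is $a$. Likewise $f(y,y)\to f(x,z)$, and as before $(x,z)\in D$. So every walk of length three has a common predecessor. Claim~2 gives $a\circ a\circ a\subseteq a\circ a$, which implies transitivity.

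\medskip
\underline{Claim 4:} If $u<v<w$ and $u<y$, then $v<y$ or $y<w$.

Lowering $w$, we may assume that $v\to w$. Lowering $u$, we may assume that it is a predecessor of $v$ and $w$. With $o$ and $\phi$ as in~\eqref{eq:phi}, we have $o<\phi(y)$ or $\phi(y)<o$. So $\phi(v)<\phi(y)$ or $\phi(y)<\phi(w)$, and the claim follows.

\medskip
All bounds below are strict. By Claim~4, two elements with a common lower bound have a common upper bound. Hence having a common upper bound is an equivalence relation $E$ on $P$.

\medskip
\underline{Claim 5:} Any two $E$-related elements have a common lower bound.

Otherwise, since $G$ is transitive on $P$, we find for all words $\omega\in\{0,1\}^*$ elements $t_{\omega0},t_{\omega1}<t'_\omega<t_\omega$ such that $t_{\omega0}$ and $t_{\omega1}$ have no common lower bound. Write $xy|z$ if there are $t'<t$ with $x,y<t'$ and $z\not<t$. Then $xy|z$ and $yz|x$ exclude each other. Indeed, their witnesses $t'<t$ and $r'<r$ lie above $y$, so $t'<r'$ or $r'<t$ by Claim~4, and thus $x<r$ or $z<t$.

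Regard the $t_\omega$ with $|\omega|=n$ as the leaves of a binary tree. If the meet of two leaves $x,y$ is not an ancestor of a leaf $z$, then $xy|z$. Colour each pair of leaves, read from left to right, by its atom. For large $n$, the Ramsey theorem for binary trees (see~\cite{Mil,Ramsey}) gives four leaves $x_1,\dots,x_4$, in this order, that span a complete binary tree of height two and whose pairs all have one colour. We have $x_1x_2|x_3$ and $x_3x_4|x_2$. The triples $(x_1,x_2,x_3)$ and $(x_2,x_3,x_4)$ lie in one orbit, so also $x_2x_3|x_1$. This contradiction proves the claim.

\medskip
Every finite subset of an $E$-class now has a lower bound. So by Claim~4, incomparability within $E$ is an equivalence relation $F$, and conditions (1) and (2) of Definition~\ref{def:layer} hold. For atoms $c,d\subseteq{<}$, say that $(c,d)$ \emph{occurs} if there are $x<y<z$ with $[x,z]=c$ and $[y,z]=d$.

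\medskip
\underline{Claim 6:} If $(c,d)$ occurs, then $d\subseteq g\circ c$ for every atom $g\subseteq{<}$.

Take such $x,y,z$ and $(y',x')\in g$. Choose $y\to y_0\to z$ and $y'\to y_0'\to x'$. Let $x_0$ be a common predecessor of $x,y_0,z$, and $z'$ one of $y',y_0',x'$. With $C=\{x_0,y_0,z\}$ and $C'=\{z',y_0',x'\}$ we get
$$f(y,y')<f(y_0,y_0')<f(x_0,x')\leq f(x,x')\leq f(y_0,x')<f(z,z').$$
Among the three points $(y,y')$, $(x,x')$, $(z,z')$, the two coordinates are ordered oppositely on every pair. So the order of the images determines their atoms: $[f(y,y'),f(x,x')]=g$, $[f(x,x'),f(z,z')]=c$, and $[f(y,y'),f(z,z')]=d$.

\medskip
In particular, $(c,d)$ occurs if and only if $(d,c)$ does, and it remains to show that all pairs occur. Fix $z$. If $(c,d)$ does not occur, then all $x$ with $[x,z]=c$ lie in one cell $K$. Choose $y$ with $K<y<z$. Then $(c,[y,z])$ occurs, and hence so does $([y,z],c)$. So there is $y_1<K$ with $[y_1,z]=[y,z]$. An automorphism that fixes $z$ and maps $y$ to $y_1$ must preserve $K$, a contradiction.
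\end{proof}

\subsection{Avoidable Equivalence Relations}

Fix a sort $P$. In this subsection $\Theta,\Theta'\in A$ are equivalence relations on $P$, and $\id_P=\id\cap P^2$.

\begin{definition}
We call $\Theta$ \emph{avoidable} if $\At$ has a binary polymorphism $h$ with $h(c,d)=h(d,c)=d$ for all atoms $c\subseteq\Theta$ and $d\not\subseteq\Theta$.
\end{definition}

Replacing $h$ by $h(h(x,y),x)$, we may assume that on any two atoms $h$ is symmetric or the first projection. We denote such an operation by $h_\Theta$. The next two lemmas do not use (S).

\begin{lemma}\label{lem:absorb}
Let $\Theta$ be avoidable and $h=h_\Theta$. The following holds for all atoms.
\begin{enumerate}
\item If $\Theta'\subseteq\Theta$ and $d\not\subseteq\Theta'$, then $h(d,c)\not\subseteq\Theta'$.
\item If $c,d\not\subseteq\Theta$, $e,e'\subseteq\Theta$, and $e\subseteq c\circ d$, then $h(e,e')$ and $h(e',e)$ are contained in $c\circ d$.
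\end{enumerate}
\end{lemma}
\begin{proof}
If (1) fails, then $c\subseteq\Theta'$, $d\subseteq\Theta$, and $h(c,d)=h(d,c)=c$. Choose $(x,y)\in d$ and $x_1,y_1$ with $(x,x_1),(y_1,y)\in c$. Apply $h$ to the configurations of $(x,x_1,x,y)$ and $(x,y,y_1,y)$. In the result consecutive points are $\Theta'$-related, but the endpoints are related by $d$. This is impossible. For (2), apply $h$ in both orders to the allowed triples $(c,d,e)$ and $(e',\id_P,e')$.
\end{proof}

A \emph{mix} of configurations $s,s'$ on $V$ is a configuration $t$ with $t(p)\in\{s(p),s'(p)\}$ for all $p\in V^2$. A \emph{$\Theta$-test} consists of configurations $s,s'$ on a finite set $V$ and pairs $p,q\in V^2$ with $s(p),s'(q)\not\subseteq\Theta$. It is \emph{passed} if some mix $t$ has $t(p),t(q)\not\subseteq\Theta$. The induction in the following proof is that of the Independence Lemma in~\cite{BK22}, which goes back to~\cite{BPmin}.

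\begin{lemma}\label{lem:test}\leavevmode
\begin{enumerate}
\item If all $\Theta$-tests are passed, then $\Theta$ is avoidable.
\item Let $\Theta$ be avoidable and $\Theta'\subseteq\Theta$. Suppose that all $\Theta'$-tests in which $s$ and $s'$ only take values contained in $\Theta$ are passed. Then $\Theta'$ is avoidable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $p_1,\dots,p_k$ be pairs at each of which $s$ or $s'$ avoids $\Theta$. We show by induction on $k$ that some mix avoids $\Theta$ at all of them. For $k\geq 2$, take one mix that works for $p_1,\dots,p_{k-1}$ and one that works for $p_2,\dots,p_k$, and apply the test to them with $p_1,p_k$. Now let $s,s'$ be induced by the two projections on a finite subset of $B^2$. Compactness gives a polymorphism of $\B$ with the required partial behaviour, and Lemma~\ref{lem:binary} gives a canonical one.

(2) Take any $\Theta'$-test and let $h=h_\Theta$. By Lemma~\ref{lem:absorb}(1) we may replace $s,s'$ by $h(s,s'),h(s',s)$. Then $s$ and $s'$ have the same $\Theta$-classes. If $q$ is not inside a class, then $s$ passes the test. Otherwise $q\in U^2$ for a class $U$. If also $p\in U^2$, let $r$ be a mix that passes the test restricted to $U$. If not, let $r$ be the restriction of $s'$ to $U$. Define $t$ as $h(r,s)$ on $U^2$ and as $s$ elsewhere. It is a configuration by Lemma~\ref{lem:absorb}(2), and it passes the test by Lemma~\ref{lem:absorb}(1).
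\end{proof}

\begin{proposition}\label{prop:avoid}
If (S) holds and $\A$ has an order atom, then there is a layer $(E,F,<)$ such that $E$ and $F$ are avoidable and $F$ contains no order atom.
\end{proposition}
\begin{proof}
Let $P^2$ contain an order atom. In a test we regard $s,s'$ as maps to $B$. We may assume that $s'(p)$ and $s(q)$ are contained in the relation being tested, since otherwise $s'$ or $s$ passes the test.

\medskip
\underline{Claim 1:} $P^2$ is avoidable.

In a test, $p$ has an entry $x$ with $s(x)\notin P$, $s'(x)\in P$, and $q$ has an entry $u$ with $s(u)\in P$, $s'(u)\notin P$. By Lemma~\ref{lem:chain}(2) there is a polymorphism $f$ such that neither $f(\cdot,s'(x))$ nor $f(s(u),\cdot)$ is constant on $P$. Suppose that $f(s(x),s'(x))\in P$. For $z\in P$, the atom between this element and $f(z,s'(x))\in P$ cannot be $[s(x),z]$, so it is $\id_P$. This contradicts the choice of $f$. Likewise $f(s(u),s'(u))\notin P$, so $f(s,s')$ passes the test.

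\medskip
\underline{Claim 2:} Let $\Theta$ be avoidable, and let $(E,F,<)$ be a layer with $E$ maximal subject to $E\subseteq\Theta$. Then $E$ is avoidable.

We first show that every $G$-orbit of pairs of $\Theta$-related lines contains a closed walk. Otherwise there is a $G$-invariant strict order on lines with an infinite increasing sequence $L_1,L_2,\dots$ inside one $\Theta$-class. Fix an atom $a\subseteq{<}$. For any layer with $E'\subseteq\Theta$ and $E'\neq E$, maximality gives $a\not\subseteq E'$. Each $L_i$ contains an infinite $a$-chain, so it meets infinitely many $E'$-classes, and the same chain works for all $E'$. We can therefore choose $x_i\in L_i$ that are pairwise inequivalent for all layers with $E'\subseteq\Theta$. By Ramsey's theorem we may assume that $[x_i,x_j]$ is the same for all $i<j$. It is an order atom contained in $\Theta$. Its layer from Proposition~\ref{prop:layer} contradicts the choice of the $x_i$.

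Now take an $E$-test with values in $\Theta$, and let $p=(x,y)$, $q=(u,v)$. A \emph{block} is a product of two lines. Let $\beta$ and $\beta'$ be the blocks of $(s(x),s'(x))$ and $(s(u),s'(u))$. Suppose that $f(s,s')$ maps $p$ into $E$, for a polymorphism $f$. Then for every $(z,z')\in\beta$ the elements $f(z,z')$ and $f(s(y),z')$ are $E$-related. Their atom cannot be $[z,s(y)]$, so they are equal. Thus $f$ does not depend on its first argument on $\beta$. The symmetric statement holds for $q$. So it suffices to find $f$ that depends on the first argument on $\beta$ and on the second argument on $\beta'$.

By the first paragraph there are blocks $\beta_0,\dots,\beta_n=\beta_0$, with $n\geq1$, such that each $(\beta_{i-1},\beta_i)$ is in the $G^2$-orbit of $(\beta,\beta')$. By Lemma~\ref{lem:chain}(2) some $f$ depends on both arguments on $\beta_0$. Let $i\geq1$ be least such that $f$ depends on the second argument on $\beta_i$. Since $f$ preserves $<$, it is constant on no block. Hence it depends on the first argument on $\beta_{i-1}$, and a shift of $f$ is as required. Lemma~\ref{lem:test}(2) proves the claim.

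\medskip
\underline{Claim 3:} If $(E,F,<)$ is a layer and $E$ is avoidable, then so is $F$.

By Lemma~\ref{lem:test}(2) we may assume that $s(V)$ and $s'(V)$ each lie in a line. Partition $V$ into the classes $U$ of variables that are $F$-related in both $s$ and $s'$. For $x,y$ in different classes let $t(x,y)=s(x,y)$ if this atom is not in $F$, and $t(x,y)=s'(x,y)$ otherwise. This orders the classes lexicographically, so triangles that meet three classes are allowed.

Fix a class $U$ and $x\in U$, and put $z=s(x)$, $z'=s'(x)$. By Definition~\ref{def:layer}(3) there is a chain $z_-\to z\to z_+$ for an atom in $<$ such that all elements of $s(V)$ outside the cell of $z$ are below $z_-$ or above $z_+$. Choose such a chain for $z'$ and $s'(V)$ too. Take $f$ from Lemma~\ref{lem:chain}(2) for $(z,z')$, and define $t$ on $U^2$ by $f(s,s')$.

Let $y\notin U$. If $s(y)>z$, then $f(z,z')<f(z_+,z')\leq f(s(y),z')$. So $f(s(y),z')$ is outside the cell that contains the image of $U$. Its atoms to this image must then come from the first coordinate, so they are the ones that $t$ assigns to $y$. The case $s(y)<z$ is symmetric. If $s(y)$ is in the cell of $z$, use $f(z,s'(y))$ instead. Thus $t$ is a configuration on $U\cup\{y\}$, and hence on $V$. It passes the test.

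\medskip
To finish, start with $\Theta=P^2$. As long as $\Theta$ contains an order atom, Proposition~\ref{prop:layer} and Claims 2 and~3 give a layer with avoidable $F\subsetneq E\subseteq\Theta$, and we replace $\Theta$ by $F$. The last layer obtained is as required.
\end{proof}

\section{Polynomial-time Tractability}\label{sec:alg}

Let $(E,F,<)$ be a layer on $P$ such that $E$ and $F$ are avoidable. We do not assume (S). Put $\ast=E\setminus F$ and fix an atom $a\subseteq{<}$.

\subsection{Two Auxiliary Algebras}

\begin{lemma}\label{lem:free}\leavevmode
\begin{enumerate}
\item $F\subseteq g\circ g^\smile$ for every atom $g\subseteq\ast$.
\item If $c,d\not\subseteq E$ are atoms and $c\circ d$ meets $\ast$, then it contains $\ast$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For an atom $e\subseteq F$ we have $h_F(e,\id_P)=e$ by Lemma~\ref{lem:absorb}(1). Since $\id_P\subseteq g\circ g^\smile$, Lemma~\ref{lem:absorb}(2) applies.

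(2) Let $g\subseteq{<}$ and $g'\subseteq{>}$ be atoms. Suppose that $h_E$ is symmetric on them, without loss of generality with value $g$. Take a configuration $v<x<y<u$ with $[x,y]=g$, $[u,v]=g'$, and a configuration $y<u<v<x$ with $[x,y]=g'$, $[u,v]=g$. Applying $h_E$ gives $x<y<u<v<x$, which is impossible. So $h_E$ is the first projection on $\{g,g'\}$. By Lemma~\ref{lem:absorb}(2), $c\circ d$ contains $g$ if and only if it contains $g'$.
\end{proof}

We define two classes of finite labelled sets. A member of $\mathcal C^\ast$ arises from a configuration by replacing every atom contained in $\ast$ by the symbol $\ast$. A member of $\mathcal C^\pm$ arises from a configuration within one line that is split into two \emph{sides} $V_-<V_+$. Here we record the side of each point, and make the replacement only inside the sides.

\begin{lemma}\label{lem:aux}
The classes $\mathcal C^\ast$ and $\mathcal C^\pm$ are the classes of finite configurations of finite relation algebras $\A^\ast$ and $\A^\pm$ with normal representations $\B^\ast$ and $\B^\pm$. Moreover:
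\begin{enumerate}
\item $\A^\ast$ has fewer order atoms than $\A$. If $F$ contains no order atom, then $\A^\pm$ has none.
\item If $\B$ satisfies (S), then so do $\B^\ast$ with the trivial partition and $\B^\pm$ with the partition into sides.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a countable labelled set all of whose subsets of size at most three are in the class in question. Its lines and cells are well defined. Order the cells of each line arbitrarily, with $V_-$ first in the case of $\mathcal C^\pm$, and replace each $\ast$ by $a$ or $a^\smile$ accordingly. We call the result a \emph{lift}. It is a configuration of $\A$. To see this, consider a triangle with a replaced edge. If the third vertex is outside the line of this edge, use Lemma~\ref{lem:free}(2). If it is in the cell of an endpoint, use Lemma~\ref{lem:free}(1). Otherwise use Definition~\ref{def:layer}(3). So membership in either class is determined by the subsets of size at most three.

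To amalgamate two members, choose lifts that agree on the common part, amalgamate them in $\B$, and make the replacement by $\ast$ again. For $\mathcal C^\pm$, first add to both lifts a common point $o$ with $[x,o]=a$ for $x\in V_-$ and $[o,y]=a$ for $y\in V_+$. The new triangles are allowed for the same reasons as above. The point $o$ keeps the amalgam in one line, with $V_-<V_+$. Now take the Fra\"iss\'e limit of the members without repeated points. Its unions of orbits of pairs form a relation algebra of which it is a normal representation.

For (1), note that $\ast$ is symmetric, that triangles without $\ast$ are unchanged, and that an order atom lies within one sort. For (2), let $\lambda$ realise a lift of the limit in $B$. The map $\sigma(\lambda x_1,\dots,\lambda x_6)$ induces a configuration on the union of the sixth powers of the parts. Since $\sigma$ preserves $E$ and $<$, the replacement by $\ast$ turns it into a configuration of the new algebra. Any realisation in the limit witnesses (S).
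\end{proof}

Write $\At^\pm$ for the structure $\At_\Pi$ of $\A^\pm$, where $\Pi$ is the partition into sides. The following definition is by induction on the number of order atoms.

\begin{definition}\label{def:tame}
A finite relation algebra $\A$ with a normal representation is \emph{tame} if
\begin{itemize}
\item its atom structure has a Siggers polymorphism, or
\item it has a layer $(E,F,<)$ such that $E$ and $F$ are avoidable, $\At^\pm$ has a Siggers polymorphism, and $\A^\ast$ is tame.
\end{itemize}
\end{definition}

All objects in this definition are finite and computable from the multiplication table, so tameness is decidable. For example, the Point Algebra has the layer $(1,\id,<)$, and $\A^\ast$ is the algebra of $=$ and $\neq$ on an infinite set.

\subsection{The Algorithm}

The algorithm contracts cycles, like van Beek's algorithm for the Point Algebra~\cite{vB}.

\begin{proposition}\label{prop:alg}
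If $\A$ is tame, then $\nsp(\A)$ is in P.
\end{proposition}
\begin{proof}
In the first case of Definition~\ref{def:tame} this follows from Theorem~\ref{thm:bulatov}. In the second case, $\nsp(\A^\ast)$ is in P by induction. Let $\ell\colon V^2\to A$ be an instance, without loss of generality with $\ell(y,x)=\ell(x,y)^\smile$. Obtain $\ell^\ast$ by adding $\ast$ to every label that meets $\ast$. By lifting, $\ell^\ast$ is satisfiable over $\A$ if and only if it is satisfiable over $\A^\ast$. Repeat the following steps.

\begin{enumerate}
\item Reject if $\ell^\ast$ is unsatisfiable. Otherwise compute the sets $\hat E$ and $\hat F$ of pairs that lie in $E$, respectively $F$, in all solutions of $\ell^\ast$. This takes two calls to $\nsp(\A^\ast)$ per pair. Both sets are equivalence relations on the same subset of $V$.
\item For distinct $\hat F$-classes $K,K'$ in one $\hat E$-class, test whether $\ell$ restricted to $K\cup K'$ has a solution in which $K$ and $K'$ are cells and $K<K'$. If not, draw an arc from $K'$ to $K$. The test is a network over $\A^\pm$ with prescribed sides, so it takes polynomial time.
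\item Accept if the arcs form no directed cycle. Otherwise choose a cycle, intersect all labels between variables of its classes with $F$, and return to Step~1.
\end{enumerate}

Every solution of $\ell$ solves $\ell^\ast$. So an arc from $K'$ to $K$ means that in every solution of $\ell$ the cell of $K'$ is below or equal to that of $K$. Hence Step~3 loses no solution, and rejection is correct. The set $\hat F$ grows from round to round, so there are $O(|V|^2)$ rounds.

Suppose that the algorithm accepts. Combining solutions of $\ell^\ast$ over $\A$ by $h_E$ gives a solution $r_E$ whose $E$-related pairs are exactly $\hat E$. Similarly we get $r_F$ from $h_F$. By Lemma~\ref{lem:absorb}(1), the solution $h_E(r_F,r_E)$ has both properties. In each $\hat E$-class, extend the arcs to a linear order $\prec$ of the $\hat F$-classes. Passing to a lift, we obtain a configuration $r$ with lines $\hat E$, cells $\hat F$, and order $\prec$. It satisfies $\ell$ on all pairs outside $\hat E\setminus\hat F$.

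We repair the pairs of cells $K\prec K'$ one after the other. There is no arc from $K'$ to $K$, so $\ell$ has a solution $t$ on $K\cup K'$ with cells $K<K'$. Replace $r$ by $t$ between $K$ and $K'$, and by $h_F(t,r)$ inside $K$ and inside $K'$. We check the triangles that have changed.
\begin{itemize}
\item A triangle inside one cell is allowed because $h_F$ is a polymorphism of $\At$.
\item If exactly two vertices share a cell, then the triangle arises from one of $t$ or one of $r$ by applying $h_F$ to the edge between them. It is allowed by Lemma~\ref{lem:absorb}(2).
\item Otherwise the triangle is allowed by Definition~\ref{def:layer}(3) or Lemma~\ref{lem:free}(2).
\end{itemize}
The new configuration has the same lines, cells, and order, and it satisfies $\ell$ between $K$ and $K'$. Since $h_F$ is conservative, no satisfied constraint becomes violated. After the last repair we have a solution of $\ell$.
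\end{proof}

\section{Proof of the Results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction on the number of order atoms that (S) implies tameness. If there is no order atom, this is Theorem~\ref{thm:noorder}. Otherwise take the layer from Proposition~\ref{prop:avoid}. By Lemma~\ref{lem:aux} and Theorem~\ref{thm:noorder}, $\At^\pm$ has a Siggers polymorphism. By Lemma~\ref{lem:aux} and induction, $\A^\ast$ is tame. So $\A$ is tame.

If $\A$ is tame, Proposition~\ref{prop:alg} applies. If not, then (S) fails, so $\B$ has no pseudo-Siggers polymorphism. Theorem~\ref{thm:bp} and membership in NP give the second item.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:siggers}]
For an algebra without layers, tameness is the stated condition. A symmetric algebra has no layers, which settles that case.

Now let $\A$ have a flexible atom. By~\cite[Section~3.1]{BK22}, where symmetry is not assumed, there is an integral algebra with a flexible atom whose network satisfaction problem is polynomial-time many-one equivalent to $\nsp(\A)$, and which satisfies the stated condition if and only if $\A$ does. So let $\A$ be integral, with flexible atom $e$. Two finite configurations without repeated points can be amalgamated by putting $e$ on all missing pairs from the first to the second. The Fra\"iss\'e limit is a normal representation. The atom $e^\smile$ is flexible too, so in a layer the relation ${<}={<}\circ{<}$ would contain both $e$ and $e^\smile$. Hence there is no layer, and Theorem~\ref{thm:main} applies.
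\end{proof}

\section{Conclusion}\label{sec:conclusion}

Network satisfaction has an effective dichotomy between P and NP-complete for all finite relation algebras with a normal representation. Apart from conservative finite-domain CSPs, the only algorithmic ingredient is cycle detection in nested linear orders.

Unless $\mathrm P=\mathrm{NP}$, the symmetric case of Theorem~\ref{thm:siggers} fails without a normal representation. Consider the symmetric algebra $24_{65}$, with atoms $\id,a,b,c$, in which the only forbidden triangle on $a,b,c$ is the one with three different atoms. It has a fully universal representation, and its network satisfaction problem is in P~\cite{BJKKW}. In its atom structure, the bijection $\{a,b\}\to\{a,c\}$ fixing $a$ is defined by requiring both $(x,y,b)$ and $(x,y,c)$ to be allowed. Three bijections of this kind compose to the transposition of $\{a,b\}$. The allowed triples in $\{a,b\}^2\times\{a,c\}$ then give the relation $z=b\Rightarrow x=y$ on $\{a,b\}$. By Theorem~\ref{thm:post}, the only idempotent operations that preserve this relation and the transposition are projections. So there is no Siggers polymorphism.

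Whether a dichotomy holds for all algebras with a fully universal representation remains open. Our proof uses homogeneity throughout. In Proposition~\ref{prop:layer}, for instance, it excludes branching orders, and these do occur in the tractable Left Linear Point Algebra.

\end{document}
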